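\documentclass{amsart}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{quest}[pro]{Question}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}

\title{Common stabilizations of high distance Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Suppose a closed orientable 3-manifold has a Heegaard splitting of genus $p$ and Hempel distance $d \ge 8$. We show that this splitting has a common stabilization of genus at most $p+q+\lceil 10q/(d-7)\rceil$ with every splitting of genus $q$. The manifold may be Haken, and no relation between $d$ and the genera is assumed. The main term, $p+q$, is the value attained by the examples of Hass, Thompson and Thurston. It follows that in a random 3-manifold, for all $g$ at once, any two splittings of genus $g$ become isotopic after $g$ stabilizations. This is sharp when $g$ is the Heegaard genus.
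\end{abstract}
\maketitle

\section{Introduction.}

By the theorem of Reidemeister and Singer, any two Heegaard splittings of a closed orientable 3-manifold have a common stabilization. The theorem does not say how large it has to be. For many years the expected answer was the {\it stabilization conjecture}, according to which the splitting of larger genus never needs to be stabilized more than once. Bachman \cite{bachman:02} introduced critical surfaces in order to study the smallest common stabilization. He named this conjecture as one of their targets, and he also asked how the relationship between two splittings depends on their distances in the sense of Hempel \cite{hempel}.

The conjecture turned out to be false \cite{htt}, \cite{bachman:13}, \cite{johnson:10}. In particular, Hass, Thompson and Thurston \cite{htt} found pairs of genus $g$ splittings which need $g$ stabilizations. The question that remains is whether this is the worst case: do splittings of genus $p$ and $q$ always have a common stabilization of genus $p+q$? The upper bounds in the literature are considerably larger. Rubinstein and Scharlemann gave a linear bound for non-Haken manifolds \cite{rs:96}, and a quadratic one in general \cite{rs:98}. The best general bound is Johnson's $\frac32 p+2q-1$ \cite{johnson:11}. For two splittings of genus $g$ it allows about $\frac52 g$ stabilizations.

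In this paper we bring the upper bound down to $p+q$, up to an error which is inversely proportional to the distance of either one of the two splittings.

\medskip
\noindent {\bf Theorem \ref{t:main}.} {\it Let $Q$ be a Heegaard splitting of a closed orientable 3-manifold, $M$, with genus $p$ and distance $d\ge 8$. Put $m=\lfloor (d-3)/5\rfloor$. If $P$ is any Heegaard splitting of $M$, of genus $q$, then $P$ and $Q$ have a common stabilization of genus}
\[p+q+\left\lceil \frac{2q}{m}\right\rceil .\]

Since $m \ge (d-7)/5$, the last term is at most $\lceil 10q/(d-7)\rceil$. Nothing is assumed about $P$, and either genus may be the larger. Scharlemann and Tomova \cite{stom} showed that if $d>2q$, then $P$ is itself a stabilization of $Q$, up to orientation. The content of Theorem \ref{t:main} lies in the remaining range, $q\ge d/2$. For example, two genus $g$ splittings, one of which has distance at least 103, become isotopic after $\lceil 1.1\,g \rceil$ stabilizations, no matter how large $g$ is.

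One high distance splitting is enough to control all of the others, and in this way we obtain the exact bound:

\medskip
\noindent {\bf Corollary \ref{c:exact}.} {\it Suppose $M$ has a Heegaard splitting of genus $p$ and distance at least $2p+17$. Then for every $g$, any two genus $g$ Heegaard splittings of $M$ become isotopic after $g$ stabilizations.}
\medskip

By a theorem of Maher \cite{maher}, this hypothesis holds for a random 3-manifold. So the examples of \cite{htt} are, generically, the worst case (Corollary \ref{c:random}).

The proof has two parts. In the first, we take a Morse function for $P$ and lower it on one side of $Q$. This costs one stabilization for each saddle of the restriction to $Q$ which faces the wrong way. We may choose the side, so we only pay for half of the saddles. The problem is thereby reduced to bounding the number of local extrema, and this is the second part:

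\medskip
\noindent {\bf Theorem \ref{t:extrema}.} {\it Under the hypotheses of Theorem \ref{t:main} there is a Morse function, $f$, on $M$ such that $P$ is a stabilization of the splitting determined by $f$, no critical point of $f$ lies on $Q$, and $f|_Q$ is a Morse function with at most $3+4(q-1)/m$ local extrema.}
\medskip

To prove this we simplify $m$ parallel copies of $Q$ at the same time, keeping their level curves far apart in the curve complex. Apart from three exceptions on each copy, an extremum can be removed unless it is caught on a foot of a handle. A foot which caught two extrema would produce an annulus that the distance forbids. Hence the copies have to share the feet, and one of them gets few.

Several of the ingredients are borrowed. The use of the classification of splittings of handlebodies to recognize a common stabilization goes back to Lei \cite{lei}. Johnson \cite{johnson:11} combined it with a count of the local maxima of a spine, and with a normal form for surfaces relative to a sweepout. Derby-Talbot \cite{dt} bounded the number of stabilizations needed to make a torus into a level surface. Following level curves through the curve complex is the method of Hartshorn \cite{hartshorn} and of \cite{stom}. What we believe to be new is the saddle count of Section \ref{s:saddles} and the averaging over copies in Section \ref{s:extrema}.

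We do not prove the bound $p+q$ in general. The argument needs one splitting of distance at least 8, and it leaves an error term. Both points are taken up in the last section.

\section{Basic Definitions.}

All manifolds are smooth, compact and orientable, and $M$ is a closed, connected 3-manifold. A {\it Heegaard splitting} of $M$ is a transversely oriented surface, $Q$, which divides $M$ into a lower handlebody, $X$, and an upper handlebody, $Y$. We write $\overline Q$ for the same surface with the opposite transverse orientation. Isotopies are required to respect the transverse orientation, so our upper bounds also hold for unoriented splittings. By {\it a stabilization} of $Q$ we mean the result of stabilizing zero or more times. Up to isotopy, it is determined by its genus.

Suppose $Q$ has genus at least two. The {\it curve graph} of $Q$ has a vertex for each isotopy class of essential simple closed curves, and an edge for each pair of classes with disjoint representatives. We write $d(\cdot,\cdot)$ for its path metric. A {\it meridian} of $X$ (or $Y$) is an essential curve which bounds a disk in $X$ (or $Y$). The {\it distance} of $Q$ is the least distance from a meridian of $X$ to a meridian of $Y$.

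A Heegaard splitting of a manifold with boundary is {\it trivial} if one of its two compression bodies is a product. A non-trivial splitting is {\it strongly irreducible} if each compressing disk on one side meets each compressing disk on the other.

When we speak of a handle decomposition of a 3-manifold, $C$, we suppose that the components of $\partial C$ have been divided into {\it incoming} and {\it outgoing} ones, and that the handles are attached to a collar of the incoming ones. They need not be attached in order of index. We will use the following known facts.

\begin{enumerate}
\item[(F1)] A handle decomposition, or a Morse function, determines a Heegaard splitting up to isotopy, by amalgamation (\cite{schultens}, \cite[Proposition 3.1]{lackenby}). For $M$ its genus is $c_1-c_0+1=c_2-c_3+1$, where $c_i$ is the number of $i$-handles. The splitting is unaffected by sliding or reordering handles, and by the birth of a cancelling pair of indices $(0,1)$ or $(2,3)$. A birth of indices $(1,2)$ stabilizes it. If a manifold is built one piece after another, then its splitting depends only on the splittings of the pieces.

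\item[(F2)] Every Heegaard splitting of a handlebody is a stabilization of the trivial one \cite{waldhausen:s3}, \cite{st:93}. Hence, if $X$ is a regular sublevel set of a Morse function on $M$, then the splitting of that function is a stabilization of $Q$.

\item[(F3)] (Haken's Lemma, \cite[Lemma 1.1]{cg}.) Let $C$ be irreducible, and let $D$ be a compressing disk for the incoming boundary of $C$. Then any Heegaard splitting of $C$ comes from a decomposition whose first handle is a 2-handle with core $D$. The dual statement holds for the outgoing boundary. If $C$ has a strongly irreducible splitting, then $\partial C$ is incompressible \cite[Theorem 2.1]{cg}.

\item[(F4)] (Untelescoping, \cite{st:94}; see also \cite[Theorem 3.4]{lackenby}.) Let $C$ be irreducible, and neither a ball nor $S^3$. Then any Heegaard splitting of $C$ is a stabilization of an amalgamation of trivial and strongly irreducible splittings, along a closed (possibly empty) surface which is incompressible in $C$ and has no sphere components.

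\item[(F5)] (See \cite[Section 3]{waldhausen:large}.) Let $\Sigma$ be a closed surface, and let $F\subset \Sigma\times [0,1]$ be incompressible, with no closed or disk components. A component of $F$ whose boundary lies in one end is parallel to a subsurface of that end. If $F$ is $\partial$-incompressible, then it is isotopic to a union of vertical annuli.
\end{enumerate}

The following is a form of the generalized Heegaard splittings of \cite{st:94}.

\begin{dfn}
Let $P$ be a Heegaard splitting of $M$, and let $L\subset M$ be a closed, transversely oriented surface. The {\it regions} of $L$ are the components of $M$ cut open along $L$. We call $L$ a {\it system for $P$} if it comes with
\begin{enumerate}
\item an ordering of the regions, such that each component of $L$ points from an earlier region into a later one, and
\item a handle decomposition of each region,
\end{enumerate}
such that $P$ is a stabilization of the splitting of $M$ which these determine. The system is {\it simple} if $L$ has no sphere components, and each region is a compression body, built either from $0$- and $1$-handles or from $2$- and $3$-handles.
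\end{dfn}

For example, any finite union of regular levels of a Morse function for $P$ is a system for $P$.

\section{Counting Saddles}
\label{s:saddles}

In this section we make no assumption about distance.

\begin{pro}
\label{p:saddles}
Let $f$ be a Morse function on $M$ whose splitting, $P_f$, has genus $q$. Let $Q$ be a Heegaard splitting of genus $p$ which misses the critical points of $f$, and suppose $f|_Q$ is a Morse function with $e$ local extrema. Then $P_f$ has a common stabilization with $Q$ or with $\overline Q$ of genus at most $p+q-1+e/2$.
\end{pro}

\begin{proof}
Call a critical point of $f|_Q$ {\it positive} if $f$ increases there as we cross from $X$ into $Y$, and {\it negative} otherwise. Let $n_+$ and $n_-$ be the numbers of positive and negative saddles. Then
\[n_++n_-=e-\chi(Q)=2p-2+e.\]
We will find a common stabilization of $P_f$ and $Q$ of genus $q+n_-$. Exchanging $X$ and $Y$ gives one of $P_f$ and $\overline Q$ of genus $q+n_+$, and the Proposition follows.

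Let $x_1,\dots,x_k$ be the critical points of $f|_Q$. By the implicit function theorem, there is a thin collar, $Q\times[-1,1]$, of $Q=Q\times\{0\}$, with $Q\times\{-1\}\subset X$, such that for each $u$ the critical points of $f(\cdot,u)$ are exactly the $x_j$, and are non-degenerate. After reparametrizing the fibers of the collar we may assume $\partial_u f(x_j,u)=\pm\epsilon$, according to the sign of $x_j$.

Let $\rho:M\to[0,1]$ be a smooth function which is $0$ below the collar, is $1$ above it, and depends only on $u$ inside it. Choose it so that $\rho''>0$ on $(-1,0)$, $\rho''<0$ on $(0,1)$, and $\rho'''(0)\neq0$. Consider the functions
\[h_\lambda=f+\lambda\rho, \qquad \lambda\ge 0.\]
Outside the collar, $h_\lambda$ has the same critical points as $f$. Inside, its critical points are the points $(x_j,u)$ for which $x_j$ is negative and $\lambda\rho'(u)=\epsilon$. The Hessian at such a point is the direct sum of the Hessian of $f(\cdot,u)$ and $\lambda\rho''(u)$. So as $\lambda$ increases, each negative critical point of index $i$ gives birth to one cancelling pair of indices $(i,i+1)$, and there are no other births or deaths. By (F1), for large $\lambda$ the splitting of $h_\lambda$ is $P_f$, stabilized $n_-$ times.

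On the other hand, for large $\lambda$ the level $h_\lambda=\lambda/2$ lies in the set where $\frac14<\rho<\frac34$, and on this set $\partial_u h_\lambda>0$. This level is therefore a graph over $Q$, and the corresponding sublevel set is isotopic to $X$. By (F2), the splitting of $h_\lambda$ is also a stabilization of $Q$.
\end{proof}

\section{Preliminary Lemmas}
\label{s:copies}

From now until the end of Section \ref{s:extrema}, $Q$ is a splitting of $M$ of genus $p\ge2$ and distance $d\ge8$, $m=\lfloor (d-3)/5\rfloor$, and $P$ is an arbitrary splitting of genus $q$. Since $d>0$, the theorems of Haken and Waldhausen imply that $M$ is irreducible, and is not $S^3$. In particular, no copy of $Q$ lies in a ball. (The boundary of such a ball would lie in a handlebody, and so would bound a ball on its other side as well.)

Identify the complement of spines of $X$ and $Y$ with $Q\times(0,1)$. An essential curve on any of the surfaces $Q\times\{t\}$ then determines a vertex of the curve graph of $Q$.

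\begin{lem}
\label{l:anchors}
There is a Morse function, $f_0$, for $P$, distinct surfaces, $Q_i=Q\times\{t_i\}$, and essential curves, $\gamma_i\subset Q_i$, for $i=1,\dots,m$, such that
\begin{enumerate}
\item $\gamma_i$ is a component of a regular level of $f_0|_{Q_i}$,
\item $d(\gamma_i,\gamma_j)\ge5$ whenever $i\neq j$, and
\item $d(\gamma_i,\mu)\ge4$ for every meridian, $\mu$, of $X$ or $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $f_0$ in general position with respect to the spines. For $a$ near $0$, some level curve of $f_0$ on $Q\times\{a\}$ is a small circle around an edge of the spine, and so is a meridian of $X$. Similarly, for $b$ near $1$ some level curve on $Q\times\{b\}$ is a meridian of $Y$. Perturb $f_0$ so that its restrictions to the surfaces $Q\times\{t\}$, $a\le t\le b$, form a generic path of functions, in the sense of Cerf.

For each $t$, some regular level curve on $Q\times\{t\}$ is essential. Indeed, a critical level contains at most two critical points. So regular level curves cut $Q\times\{t\}$ into disks, and pieces with $\chi\ge-2$ and at least two boundary components. Each piece has genus at most one. If all of the curves were inessential, one of the pieces would have genus $p$.

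A regular level curve persists when $t$ is varied slightly, and distinct level curves on the same surface are disjoint. By compactness, the level curves contain a path in the curve graph from a meridian of $X$ to a meridian of $Y$. Along this path, the distance to the set of meridians of $X$ takes each of the values $0,1,\dots,d$. Let $\gamma_i$ be a curve at which it takes the value $5i-1$. Since $5m-1\le d-4$, conditions (2) and (3) follow from the triangle inequality. By (2), no two of these curves lie on the same surface.
\end{proof}

Let $\cQ=Q_1\cup\dots\cup Q_m$ and $\gamma=\gamma_1\cup\dots\cup\gamma_m$. The surface $\cQ$ cuts $M$ into two handlebodies and $m-1$ products. We will move $\cQ$ by isotopies, always carrying along the identification of each $Q_i$ with $Q$. An essential curve, $c\subset Q_i$, is {\it close} if $d(c,\gamma_i)\le2$. From here on, the distance of $Q$ is used only through the next Lemma.

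\begin{lem}
\label{l:close}
Let $N$ be the closure of a component of $M-\cQ$.
\begin{enumerate}
\item No close curve bounds a disk in $N$.
\item If $A\subset N$ is a properly embedded annulus whose boundary curves are close, then $A$ is parallel in $N$ to an annulus in a single $Q_i$.
\end{enumerate}
\end{lem}

\begin{proof}
A close curve is not a meridian, which gives (1). In particular, $A$ is incompressible. Suppose $N$ is a product. If $A$ joined $Q_i$ to $Q_j$, with $i\ne j$, then its boundary curves would be isotopic in $Q$, and we would have $d(\gamma_i,\gamma_j)\le4$. So $\partial A$ lies in one end of $N$, and (F5) applies. Now suppose $N$ is a handlebody, bounded by $Q_i$. If $A$ is not $\partial$-parallel, then a $\partial$-compression of $A$ yields an essential disk disjoint from $A$. Its boundary is a meridian within distance $3$ of $\gamma_i$, a contradiction.
\end{proof}

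\begin{dfn}
Let $S$ be a closed surface transverse to $\cQ$. We say $S$ is {\it tame} if, for each $i$, every curve of $S\cap Q_i$ which is essential in $Q_i$ is within distance $1$ of $\gamma_i$. We say $S$ is {\it clean} if it is tame, it meets every $Q_i$, and every curve of $S\cap\cQ$ is essential in $\cQ$.
\end{dfn}

Note that $S$ is tame whenever it contains $\gamma$, or is disjoint from $\gamma$.

\begin{lem}
\label{l:trivial}
If $S$ is tame, then the curves of $S\cap\cQ$ which are inessential in $S$ can be removed by an isotopy of $\cQ$. This isotopy creates no new curves, and changes $\cQ$ only inside disks of $\cQ$ bounded by curves of $S\cap\cQ$.
\end{lem}

\begin{proof}
Let $\Delta\subset S$ be an innermost disk. If $\partial\Delta$ were essential in $\cQ$ it would be close, contrary to Lemma \ref{l:close}. So it bounds a disk, $\Delta'\subset\cQ$. The sphere $\Delta\cup\Delta'$ bounds a ball. The interior of this ball misses $\cQ$, because no $Q_i$ lies in a ball. Push $\Delta'$ across the ball and slightly past $\Delta$, and repeat.
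\end{proof}

\begin{lem}
\label{l:incompressible}
If $S$ is clean and $C$ is a region of $S$, then $\cQ\cap C$ is incompressible in $C$, and has no closed or disk components. Every curve in $\cQ\cap C$ which does not bound a disk in $\cQ\cap C$ is close.
\end{lem}

\begin{proof}
There are no closed or disk components, by the definition of clean. Let $c$ be a curve in a component, $E\subset Q_i$. A disk in $Q_i$ bounded by $c$ cannot contain a curve of $S\cap Q_i$, so it lies in $E$. Hence if $c$ bounds no disk in $E$, then it is essential in $Q_i$. It is then close, as it is disjoint from $\partial E$. Incompressibility now follows from Lemma \ref{l:close}.
\end{proof}

\section{Clean Systems}
\label{s:clean}

We now rearrange the handles of $P$ so that they miss $\cQ$, and are separated from each other by a clean surface. It is important that $\gamma$ remains level throughout, since this is what keeps the copies of $Q$ far apart in the curve graph.

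\begin{thm}
\label{t:clean}
After an isotopy of $\cQ$ which fixes $\gamma$, there is a simple system for $P$ which contains $\gamma$ and is clean.
\end{thm}

\begin{proof}
We build the system in three stages.

\medskip
\noindent \underline{Stage 1:} {\it Compressing the levels which contain $\gamma$}.
\medskip

After moving each $\gamma_i$ to a nearby level, we may assume that $\gamma$ lies in a union, $L$, of regular levels of $f_0$ which is transverse to $\cQ$. This is a system for $P$. We simplify it by two operations, neither of which changes $L$ near $\gamma$.

(a) Suppose $B$ is a ball which meets $L$, and whose boundary misses $L$. Then $B$ contains no $\gamma_i$. If it did, then applying Lemma \ref{l:trivial} to the tame surface $\partial B$ would move $Q_i$ into $B$. Delete $L\cap B$ from $L$. This merges the regions inside $B$ with the region, $C$, which contains $\partial B$. The regions inside $B$ are adjacent only to each other and to $C$, so we may first reorder to make all of these regions consecutive. Their handles, taken in order, then form a decomposition of the merged region.

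(b) Suppose (a) is not available. Then $L$ has no sphere components, and every region is irreducible. Suppose that some curve in $L-\gamma$, essential in $L$, bounds a disk, $D$, in a region. By (F3), we may take a neighborhood of $D$ to be the first or last handle of that region. Transfer this handle to the region on the other side of $\partial D$. The effect is to compress $L$ along $D$.

Each operation yields a new system for $P$. Operation (b) lowers the sum of the squares of the genera of the components of $L$. Operation (a) does not raise this sum, and lowers the number of components. So we arrive at a system, $L\supset\gamma$, with no spheres and with irreducible regions, such that
\begin{equation}
\label{e:rel}
\text{the boundary of every compressing disk for $L$ meets $\gamma$.}
\end{equation}

\medskip
\noindent \underline{Stage 2:} {\it Adding thin surfaces}.
\medskip

Apply (F4) to each region of $L$, and let $T$ be the union of the resulting incompressible surfaces. Then $L\cup T$ is a system for $P$, and the splitting of each of its regions is trivial or strongly irreducible. Make $L\cup T$ transverse to $\cQ$ by a perturbation away from $\gamma$. It is tame, so by Lemma \ref{l:trivial} we may assume that every curve of $(L\cup T)\cap\cQ$ is essential in $L\cup T$.

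Suppose one of these curves is inessential in $\cQ$. An innermost one bounds a disk in $\cQ$, disjoint from $\gamma$, which is a compressing disk for $L\cup T$. This contradicts either (\ref{e:rel}) or the incompressibility of $T$. Hence, $L\cup T$ is clean.

\medskip
\noindent \underline{Stage 3:} {\it Adding thick surfaces}.
\medskip

Let $C$ be a region of $L\cup T$ whose splitting is strongly irreducible. We use the labelling argument of \cite{rs:96}, with one parameter. Let $H_s$, $0<s<1$, be copies of the Heegaard surface which sweep out $C$ between spines of the two compression bodies, in general position with respect to $\cQ$. The values of $s$ for which $H_s$ is transverse to $\cQ$ form finitely many intervals, and adjacent intervals are separated by a single tangency. Label an interval ``down" (``up") if, for $s$ in it, some curve of $H_s\cap\cQ$ is essential in $H_s$ and bounds a disk in $C$ below (above) $H_s$.

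The curves just before and just after a tangency can be made disjoint in the Heegaard surface. So by strong irreducibility, the two labels cannot occur on the same interval, or on adjacent intervals.

For $s$ near $0$, each curve of $H_s\cap\cQ$ either bounds a disk below $H_s$, or is parallel to a curve of $\partial C\cap\cQ$. A curve of the second kind is not null-homotopic in $C$, since $\partial C$ is incompressible, by (F3). It follows that the first interval is not labelled ``up". In the same way, the last interval is not labelled ``down". Hence some interval has no label, and we choose $H_s$ from it.

Let $\cG$ be the union of $L\cup T$ with one such surface for each $C$. This is a simple system for $P$ which contains $\gamma$. Apply Lemma \ref{l:trivial} to it. If a curve which is inessential in $\cQ$ remained, then an innermost one would bound a compressing disk for one of the chosen surfaces, $H_s$, and so would give it a label. Therefore $\cG$ is clean.
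\end{proof}

\begin{lem}
\label{l:disk}
Let $\cG$ be a clean simple system which contains $\gamma$, and let $V$ be a region which is neither a product nor a solid torus. Then there is a parallel copy, $S$, of $\partial_+V$ in the interior of $V$ such that $\cG\cup S$ is clean, and such that the compression body, $V'\subset V$, with $\partial_+V'=S$ contains an essential disk disjoint from $\cQ$.
\end{lem}

\begin{proof}
Among all copies, $S$, for which $\cG\cup S$ is clean, and all essential disks, $D\subset V'$, choose a pair which minimizes $|D\cap\cQ|$. Note that tameness is automatic, since $\gamma\subset\cG$. Let $F=\cQ\cap V'$, and suppose $D\cap F\ne\emptyset$.

By Lemma \ref{l:incompressible}, $F$ is incompressible, so $D\cap F$ contains no circles. If some arc of $D\cap F$ cut off a disk from $F$, then surgery on $D$ along an outermost such disk would give an essential disk with fewer intersections. So all of the arcs are essential in $F$. Let $\alpha$ be one which is outermost in $D$. Let $\Delta\subset D$ be the disk that it cuts off, and let $E$ be the component of $F$ which contains it.

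If $E$ is not an annulus, push $S$ across $\Delta$. This cuts $F$ along $\alpha$ and creates no disk components, so the new curves are essential in $\cQ$. As it lowers $|D\cap\cQ|$, we have a contradiction.

If $E$ is an annulus, then $\partial$-compressing it along $\Delta$ gives a disk which is disjoint from $F$. By minimality this disk is inessential, so $E$ is parallel into $S$. Push $S$ across the solid torus of parallelism. This deletes $E$ from $F$, along with any components inside the solid torus, and again $|D\cap\cQ|$ goes down.
\end{proof}

\begin{cor}
\label{c:blocks}
There is a clean simple system, $\cP$, for $P$, each of whose regions is one of the following:
\begin{itemize}
\item a product,
\item a solid torus disjoint from $\cQ$, or
\item a {\rm block}, by which we mean a compression body with a chosen essential disk, disjoint from $\cQ$, which cuts it into one or two products.
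\end{itemize}
There are at most $2q-2$ blocks.
\end{cor}

\begin{proof}
Begin with the system of Theorem \ref{t:clean}. For each region, $V$, let
\[\kappa(V)=\tfrac12\left(\chi(\partial_-V)-\chi(\partial_+V)\right).\]
This is $c_1-c_0$ or $c_2-c_3$, computed in $V$. So by (F1), $\sum\kappa(V)\le 2q-2$. Also, $\kappa(V)\ge 0$, with equality exactly for products and solid tori.

If $\kappa(V)>0$, let $S$ and $D$ be the surface and disk of Lemma \ref{l:disk}. Let $S'$ be the frontier in $V'$ of a thin neighborhood of $S\cup D$. Then $S'$ has no sphere components, and its curves of intersection with $\cQ$ are parallel in $\cQ$ to those of $S$. Add $S$ and $S'$ to the system. This divides $V$ into a product, a block, and one or two compression bodies whose values of $\kappa$ add up to $\kappa(V)-1$. Continue with these compression bodies.

Finally, $\cQ$ meets each solid torus region in incompressible annuli. These are $\partial$-parallel, so they miss some core. Add the boundary of a small neighborhood of this core to the system. None of these subdivisions changes the Heegaard splitting.
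\end{proof}

\section{Removing Extrema}
\label{s:extrema}

Let $F\subset\Sigma\times[0,1]$ be incompressible, with no closed or disk components. A component, $E$, of $F$ is a {\it cap} if it misses one of the two ends. By (F5), a cap cuts off a product, $\Pi(E)$, between $E$ and a subsurface, $H(E)$, of the other end. Any component of $F$ inside $\Pi(E)$ is again a cap, and the products of two caps are either nested or disjoint.

The next Lemma is a version of the general position theorem of Roussarie and Thurston (see \cite{thurston}). We include a proof of the form that we need.

\begin{lem}
\label{l:flat}
$F$ can be isotoped so that the height function restricts to a Morse function with exactly one interior local extremum on each cap, and with none on the other components.
\end{lem}

\begin{proof}
Once the other components are in place, each cap, $E$, can be isotoped in their complement to the graph of a small function on $H(E)$ with one interior extremum. So we may assume there are no caps. We induct on $-\chi(F)$. If $F$ is $\partial$-incompressible, then it is isotopic to a union of vertical annuli.

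Otherwise, $F$ has a $\partial$-compression, say toward the top. It does not lie on an annulus, since each annulus of $F$ meets both ends. After an isotopy, the part of $F$ above some level, $\Sigma\times\{a\}$, consists of vertical annuli and a pair of pants with one saddle. The part below, $F'$, is a copy of $F$ cut along an essential arc. It is incompressible, and has no disk components. If $F'$ has no caps, then we are done by induction.

If $F'$ has a cap, $E$, then the arc was separating, and all other components of $F'$ reach the bottom. Hence $H(E)$ meets no other component of $F'$. The saddle is a band in $\Sigma\times\{a\}$ which joins $\partial E$ to a curve, $c$, of $\partial(F'-E)$. Since $c$ lies outside $H(E)$, so does the band. Raise $E$ through $\Pi(E)$ to the level of the saddle. Now $F$ has a horizontal piece, which is the union of $H(E)$, the band, and a collar of $c$. The surface descends vertically from $c$, and rises vertically from each of the other boundary curves of this piece, of which there is at least one. We may therefore tilt the piece so that its only critical points are saddles. What remains below is $F'-E$, to which the induction applies.
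\end{proof}

\begin{thm}
\label{t:extrema}
There is a Morse function, $f$, on $M$ such that $P$ is a stabilization of the splitting determined by $f$, no critical point of $f$ lies on $Q$, and $f|_Q$ is a Morse function with at most $3+4(q-1)/m$ local extrema.
\end{thm}

\begin{proof}
It suffices to prove this for a surface isotopic to $Q$. Let $\cP$ be the system of Corollary \ref{c:blocks}, and let $\mathcal D$ be the union of the chosen disks in its blocks. A {\it cell} is a product region of $\cP$, or one of the products obtained by cutting a block along its disk. Each disk leaves two copies of itself in the boundaries of the cells. We call these copies {\it feet}. There are at most $4(q-1)$ of them.

We will isotope $\cQ$, keeping $\cP$ clean, and keeping $\cQ$ disjoint from $\mathcal D$ and from the solid torus regions. By Lemma \ref{l:incompressible}, $\cQ$ will then always meet each cell in an incompressible surface with no closed or disk components, and so we may speak of its caps. A cap, $E$, is {\it innermost} if $\Pi(E)$ contains no other cap. We say $E'$ is the {\it parent} of $E$ if $\Pi(E')$ is the smallest of the products which properly contain $\Pi(E)$. Every cap is either innermost or a parent.

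\medskip
\noindent \underline{Stage 1:} {\it Two moves}.
\medskip

{\bf Move 1.} Let $E\subset Q_i$ be an innermost cap such that $H(E)$ contains no foot. Since $\partial E$ misses the feet, $H(E)$ is a subsurface of $\cP$.

We claim that $H(E)$ misses $\mathcal D$. If not, it contains the boundary of a disk, $D\subset\mathcal D$, which lies on the side of $\cP$ opposite to $E$. Extend $D$ by a vertical annulus in $\Pi(E)$. The result is a disk whose interior misses $\cQ$. Its boundary does not bound a disk in $E$, because $\partial D$ is essential in $\cP$. So its boundary is close, by Lemma \ref{l:incompressible}, and this contradicts Lemma \ref{l:close}.

Provided that $\partial E$ is not all of $Q_i\cap\cP$, push $E$ across $\Pi(E)$ and slightly past $H(E)$. This deletes the curves $\partial E$ from $\cQ\cap\cP$.

\medskip

{\bf Move 2.} Let $E'$ be the parent of $E$. Remove from $\Pi(E')$ the products of all caps whose parent is $E'$. What is left is a product whose interior misses $\cQ$. One of its ends is $E'$, and the other contains $E$. Let $c\subset E$ be a curve parallel to a component of $\partial E$, and let $A$ be the vertical annulus in this product which joins $c$ to a curve, $c'\subset E'$.

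The curves $c$ and $c'$ are not null-homotopic in the cell, so they are close, by Lemma \ref{l:incompressible}. By Lemma \ref{l:close}, $E$ and $E'$ belong to the same $Q_i$, and $A$ is parallel, in the complement of $\cQ$, to an annulus, $R\subset Q_i$. Since $E\ne E'$, the annulus $R$ contains at least one curve of $Q_i\cap\cP$.

Provided that $R$ does not contain all of $Q_i\cap\cP$, isotope $Q_i$ to $(Q_i-R)\cup A$. As $A$ lies in the interior of a cell, this deletes the curves in $R$ from $\cQ\cap\cP$.

\medskip

Each move deletes some curves of $\cQ\cap\cP$, leaves the others where they were, and leaves at least one on each $Q_i$. So $\cP$ stays clean. After either move, $\cQ$ still misses $\mathcal D$ and the solid torus regions. Since $|\cQ\cap\cP|$ decreases, we reach a position in which neither move is possible.

\medskip
\noindent \underline{Stage 2:} {\it Counting the remaining caps}.
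\medskip

Fix $i$. If $E\subset Q_i$ is innermost and $H(E)$ contains no foot, then $\partial E=Q_i\cap\cP$. Each curve has only two sides in $Q_i$, so there are at most two such caps.

Now suppose $E'\subset Q_i$ is the parent of $E$. Then $E\subset Q_i$, and the annulus $R$ of Move 2 contains all of $Q_i\cap\cP$. Since $E\neq E'$, the complement of $R$ in $Q_i$ has two components, one in $E$ and one in $E'$. Each has positive genus, because $R$ is essential. All other components of $Q_i-\cP$ lie in $R$. So $E$ and $E'$ are the only components of $Q_i-\cP$ of positive genus, and this determines them. Hence, $Q_i$ contains at most one parent.

Every other cap, $E$, is innermost, and $H(E)$ contains a foot. Distinct innermost caps in a cell have disjoint products, so no foot is used twice. If $e_i$ denotes the number of caps in $Q_i$, we conclude that
\[\sum_{i=1}^m e_i\le 3m+4(q-1).\]
Choose $i$ with $e_i\le 3+4(q-1)/m$, and discard the other components of $\cQ$.

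\medskip
\noindent \underline{Stage 3:} {\it Constructing the function}.
\medskip

Because the regions are ordered, we can assign heights to the components of $\cP$ so that in each region the incoming components are lower than the outgoing ones. Extend over each cell by the height function of a product structure in which $Q_i$ is as in Lemma \ref{l:flat}. In a block, these functions fit together with one critical point, of index $1$ or $2$, in a neighborhood of the chosen disk which misses $Q_i$. On each solid torus region use a function with two critical points, of indices $0$ and $1$ or of indices $2$ and $3$. Smooth the result along $\cP$, to which $Q_i$ is transverse.

We obtain a Morse function, $f$, which determines the same Heegaard splitting as $\cP$. Its critical points miss $Q_i$, and $f|_{Q_i}$ is a Morse function with exactly $e_i$ local extrema.
\end{proof}

\section{Common Stabilizations}

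We can now assemble the results stated in the introduction. We need one more fact, from \cite[Section 2]{htt}: a splitting, $S$, of genus $g$ has a common stabilization with $\overline S$ of genus $2g$. It is obtained by joining two parallel copies of $S$ with a tube.

\begin{thm}
\label{t:main}
Let $Q$ be a Heegaard splitting of a closed orientable 3-manifold, $M$, with genus $p$ and distance $d\ge 8$. Put $m=\lfloor (d-3)/5\rfloor$. If $P$ is any Heegaard splitting of $M$, of genus $q$, then $P$ and $Q$ have a common stabilization of genus $p+q+\lceil 2q/m\rceil$.
\end{thm}

\begin{proof}
Let $n=p+q+\lceil 2q/m\rceil$, and let $f$ be the function of Theorem \ref{t:extrema}. Its splitting, $P_f$, has genus at most $q$. By Proposition \ref{p:saddles}, $P_f$ has a common stabilization with $Q$ or $\overline Q$ whose genus is an integer no larger than
\[p+q+\frac12+\frac{2(q-1)}{m},\]
and hence no larger than $n$. Since $P$ is a stabilization of $P_f$, the genus $n$ stabilization of $P$ is isotopic to that of $Q$ or to that of $\overline Q$.

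In the first case we are done. In the second, the genus $n$ stabilizations of $P$ and $\overline Q$ agree, and therefore so do those of $\overline P$ and $Q$. But $n\ge 2\min(p,q)$. So in genus $n$, either $Q$ and $\overline Q$ have the same stabilization, or $P$ and $\overline P$ do. Either way, so do $P$ and $Q$.
\end{proof}

\begin{cor}
\label{c:exact}
Suppose $M$ has a Heegaard splitting of genus $p$ and distance at least $2p+17$. Then for every $g$, any two genus $g$ Heegaard splittings of $M$ become isotopic after $g$ stabilizations.
\end{cor}

\begin{proof}
Let $Q$ be the given splitting, and $d$ its distance. Let $P$ be any splitting of genus $g$. It is enough to show that the genus $2g$ stabilization of $P$ is a stabilization of $Q$.

If $2g<d$, then by the theorem of Scharlemann and Tomova \cite{stom}, $P$ is a stabilization of $Q$ or of $\overline Q$. These have a common stabilization of genus $2p\le 2g$.

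If $2g\ge d$, then since $m\ge(d-7)/5$,
\[g-\frac{2g}{m}\ \ge\ \frac d2\cdot\frac{d-17}{d-7}\ \ge\ \frac{d-17}{2}\ \ge\ p.\]
Hence $p+g+\lceil 2g/m\rceil\le 2g$, and Theorem \ref{t:main} applies.
\end{proof}

Fix $p\ge2$, and a finite symmetric generating set for the mapping class group of the closed surface of genus $p$. Following Dunfield and Thurston \cite{dunfield}, let $M_k$ be the manifold obtained by regluing the genus $p$ splitting of $S^3$ by a random word of length $k$.

\begin{cor}
\label{c:random}
With probability tending to $1$ as $k\to\infty$, both of the following hold.
\begin{enumerate}
\item For every $g$, any two genus $g$ Heegaard splittings of $M_k$ become isotopic after $g$ stabilizations.
\item There are two genus $p$ Heegaard splittings of $M_k$ which do not become isotopic after fewer than $p$ stabilizations.
\end{enumerate}
\end{cor}

\begin{proof}
Let $Q$ be the defining splitting of $M_k$, and $d$ its distance. Maher \cite{maher} showed that there is an $\ell>0$ such that $d\ge\ell k$, with probability tending to $1$. So (1) follows from Corollary \ref{c:exact}. Statement (2) is known, and is included only to show that (1) is sharp. By \cite{johnson:08}, every common stabilization of $Q$ and $\overline Q$ has genus at least $\min(2p,d/2)$.
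\end{proof}

Finally, we may apply Theorem \ref{t:main} with $Q$ as the larger of the two splittings. The resulting bound does not involve the genus of $Q$ at all.

\begin{cor}
Let $h$ be the Heegaard genus of $M$, and let $Q$ be a splitting of $M$ of distance $d\ge8$. After $h+\lceil 2h/m\rceil\le3h$ stabilizations, $Q$ becomes a stabilization of every minimal genus splitting of $M$.
\end{cor}

\section{Open Questions}

\subsection{The error term}

The term $\lceil 2q/m\rceil$ comes from caps which are caught on feet. Averaging makes these scarce, but it does not get rid of them.

\begin{quest}
Is there a number, $d_0$, such that a splitting of genus $p$ and distance at least $d_0$ has a common stabilization of genus $p+q$ with every splitting of genus $q$?
\end{quest}

By Proposition \ref{p:saddles}, it would be enough to arrange that $f|_Q$ has at most three local extrema.

\subsection{Low distance}

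Proposition \ref{p:saddles} holds for all pairs of splittings. What fails in low distance is Lemma \ref{l:close}. The annulus between two nested caps may then be essential in $X$ or $Y$, and our argument gives no bound on the number of caps nested around a single foot.

\begin{quest}
Does Theorem \ref{t:main} have an analogue for all strongly irreducible splittings? Do arbitrary splittings of genus $p$ and $q$ of a closed orientable 3-manifold have a common stabilization of genus $p+q$?
\end{quest}

\end{document}
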